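\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\len}{\mathsf{len}}
\newcommand{\cp}{\mathsf{cap}}
\newcommand{\diam}{\operatorname{diam}}

\title{{\bf Vertex cuts and multi-flows in planar graphs}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that planar graphs have a bounded multi-commodity max-flow/min-cut gap when the capacities are on the vertices and the demands are arbitrary. The same holds for polymatroid capacities. The previous bound was $O(\log k)$ for $k$ commodities, and a constant was known only for restricted demands.

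The proof is a reduction to the edge-capacitated case, which was recently settled by OpenAI. Its main step is a structure theorem that does not depend on that result: every planar metric embeds, with constant expected distortion, into a random $1$-sum of weighted grids in which all vertical edges between two given rows have the same length.
\end{abstract}

\section{Introduction}

In a network with edge capacities, the worst ratio between the sparsest cut and the maximum concurrent flow equals the worst $L_1$ distortion of a shortest-path metric on the underlying graph \cite{LLR95,AR98,GNRS04}. Whether this ratio is bounded for planar graphs was long a central question about metric embeddings. Rao \cite{Rao99} proved an upper bound of $O(\sqrt{\log n})$, and Lee and Raghavendra \cite{LR10} used coarse differentiation to prove a lower bound of $2$. A recent preprint answers the question.

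\begin{theorem}[OpenAI {\cite[Theorem 1.1]{OAI26}}]\label{thm:edge}
There is a constant $\alpha$ such that the shortest-path metric of every finite connected planar graph with positive edge lengths embeds into $L_1$ with distortion at most $\alpha$.
\end{theorem}

This paper concerns networks whose capacities are on the vertices. They are more general, since an edge capacity can be placed on a vertex that subdivides the edge. No reduction in the opposite direction was known, and $L_1$ embeddings do not by themselves bound the gap for vertex capacities \cite{FHL08,LMM15}.

\medskip
\noindent
{\bf Multi-commodity flows and vertex cuts.}
We use the polymatroid model of Chekuri, Kannan, Raja, and Viswanath \cite{CKRV12}. Let $G=(V,E)$ be a connected undirected graph, and let $E(v)$ be the set of edges at $v$. Each vertex has a monotone submodular function $\cp_v:2^{E(v)}\to\R_+$ with $\cp_v(\emptyset)=0$. A multi-flow is {\em feasible} if, for all $v$ and $F\subseteq E(v)$, the edges of $F$ together carry at most $\cp_v(F)$ units. Given pairs $s_i\neq t_i$ with demands $D_i>0$, for $1\le i\le k$, let $\lambda^*$ be the largest $\lambda$ for which a feasible multi-flow sends $\lambda D_i$ units between $s_i$ and $t_i$ for all $i$.

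For $S\subseteq V$, let $\cp(S)$ be the minimum of $\sum_v\cp_v(F_v)$ over all ways to assign each edge leaving $S$ to one of its endpoints, where $F_v$ is the set assigned to $v$. Put
\[
\Phi^*=\min_{S\subseteq V}\ \frac{\cp(S)}{\sum_i D_i\,|\mathbf 1_S(s_i)-\mathbf 1_S(t_i)|},
\]
omitting sets with denominator zero. Then $\lambda^*\le\Phi^*$, and $\Phi^*/\lambda^*$ is the {\em flow/cut gap}. (In \cite{CKRV12,LMM15} one may delete an arbitrary set of edges, which can only lower $\Phi^*$.) Vertex capacities $c(v)$ correspond, up to a factor of $2$, to setting $\cp_v(F)=c(v)$ for all nonempty $F$. In that case $\cp(S)$ is the least capacity of a vertex set covering the edges that leave $S$.

\medskip
\noindent
{\bf Earlier bounds for vertex capacities.}
In general graphs the gap is $O(\log k)$. This is due to Feige, Hajiaghayi, and Lee \cite{FHL08} for vertex capacities and to \cite{CKRV12} for polymatroids. Both papers obtain a constant in planar graphs when the demands have product form. Brinkman, Karagiozova, and Lee \cite{BKL07} proved a bound of $O(\sqrt{\log k})$ for vertex-capacitated series-parallel graphs. Lee, Mendel, and Moharrami \cite{LMM15} obtained a constant when all terminals lie on one face of a planar graph, answering a question of Chekuri and Kawarabayashi. Krauthgamer, Lee, and Rika \cite{KLR19} extended this to $O(\gamma)$ for $\gamma$ faces. For planar graphs with arbitrary demands, we know of no earlier bound better than $O(\log k)$.

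\subsection{Results and techniques}

\begin{theorem}\label{thm:main}
There is a constant $C$ such that $\Phi^*\le C\lambda^*$ for every planar graph, all polymatroid capacities, and all demands.
\end{theorem}

For vertex capacities this has the following consequence. Suppose that every vertex set of a planar graph has capacity at least the total demand of the pairs that it meets or disconnects. Then a $1/C$ fraction of all demands can be routed simultaneously. Corollary~\ref{cor:genus} extends the theorem to graphs of bounded genus with boundedly many apex vertices.

Theorem~\ref{thm:main} follows from a strong form of $L_1$ embedding. A cut {\em splits} a set $A$ if $A$ meets both of its sides. For a non-negative measure $\mu$ on cuts, let $\mu[A]$ be the mass of the cuts that split $A$, and write $\mu[x,y]=\mu[\{x,y\}]$. For a finite metric space $(X,d)$, let $\kappa(X)$ be the least $\kappa\geq1$ for which some $\mu$ satisfies
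\begin{equation}\label{eq:kappa}
\mu[x,y]\ge d(x,y)\quad\text{for all }x,y\in X,
\qquad
\mu[A]\le\kappa\diam(A)\quad\text{for all }A\subseteq X.
\end{equation}
Requiring the upper bound only when $|A|=2$ gives the usual $L_1$ distortion. In the language of Bryant and Tupper \cite{BT14}, $\kappa(X)$ is the $L_1$ distortion of the diameter diversity of $X$. It is $O(\log|X|)$ in general \cite{JS23}.

\begin{theorem}\label{thm:kappa}
Every planar graph metric $X$ has $\kappa(X)=O(\alpha)$, where $\alpha$ is the constant of Theorem~\ref{thm:edge}.
\end{theorem}

An $L_1$ embedding of small distortion can be very far from satisfying \eqref{eq:kappa}. The embedding of the recursive graph $K_{2,2n}^{\oslash k}$ in \cite[Section 5]{LR10} has distortion below $2$ and cuts each edge with probability $2^{-k}$. Yet every cut in its support splits the unit ball around the terminal $s$. To satisfy \eqref{eq:kappa}, the edges near a point must be cut together, and this must happen at every point and every scale.

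We first treat {\em strips}. A strip is a weighted grid in which the vertical edges between two consecutive rows all have the same length, while the horizontal lengths are arbitrary. In Section~\ref{sec:strips} we shorten the horizontal edges of randomly chosen rows as far as possible, subject to approximately preserving large distances. Minimality forces every ball of the original metric to be enclosed by a short subgraph. We then apply Theorem~\ref{thm:edge} to the shortened grid; this is its only use in the paper. A large connected cut through a ball must cross the enclosing subgraph, and the small cuts can be merged with one another.

The general case reduces to strips by the following theorem, proved in Section~\ref{sec:structure}.

\begin{theorem}\label{thm:structure}
For every planar graph metric $(V,d)$ there is a random metric $\delta\geq d$ on $V$ such that $(V,\delta)$ is a $1$-sum of subsets of strips and
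\[
\E\diam_\delta(A)\le O(1)\cdot\diam_d(A)\qquad\text{for every }A\subseteq V.
\]
\end{theorem}

We exhaust the graph by subgraphs $H_0\subseteq H_1\subseteq\cdots$, each obtained from the previous one by adding strip-like pieces inside faces. We detach $H_j$ from $H_{j-1}$ by the peeling method of Lee and Sidiropoulos \cite{LS09}. Each peeling loses a constant factor, and the number of rounds is unbounded. To offset these losses we also lengthen edges. In a face bounded by two geodesics, lengthening the edges of just two strip-like subgraphs expands {\em all} distances between boundary vertices by any prescribed factor. An edge pays for this only in the round in which it joins the subgraph, and its costs in the earlier rounds decrease geometrically.

We do not optimize constants, and we do not address the running time needed to find the cut.

\section{Preliminaries}

All spaces are finite. We allow distinct points to be at distance zero unless we say otherwise. Theorem~\ref{thm:edge} extends to this setting by contracting the edges of length zero. The shortest-path metric of a graph $R$ is $d_R$, and that of a length function $\ell$ is $d_\ell$. The closed ball of radius $r$ around $x$ is $B(x,r)$.

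\subsection{Cuts and partitions}

A partition splits $A$ if $A$ meets two of its parts. We use the notation $\pi[A]$ for measures $\pi$ on partitions as well.

\begin{observation}\label{obs:basic}
\begin{enumerate}
\item[(a)] A measure $\pi$ on partitions gives a measure $\mu$ on cuts with $\mu[x,y]=\frac12\pi[x,y]$ and $\mu[A]\le\pi[A]$: place each part on a uniformly random side.
\item[(b)] Given a measure $\mu$ on cuts and $s>0$, select each cut $S$ independently with probability $1-e^{-\mu(S)/s}$, and let $\Pi(\mu,s)$ be the common refinement of the selected cuts. It splits $A$ with probability $1-e^{-\mu[A]/s}$.
\item[(c)] If a random metric $\delta\ge d$ always has $\kappa(X,\delta)\le\kappa$, and $\E\diam_\delta(A)\le c\diam_d(A)$ for all $A$, then averaging the measures gives $\kappa(X,d)\le c\kappa$.
\end{enumerate}
\end{observation}

Passing to a subset does not increase $\kappa$.

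\subsection{Strips and $1$-sums}

\begin{definition}
A {\em strip} is the shortest-path metric of a grid $\{1,\dots,m\}\times\{t_0,\dots,t_N\}$, where the {\em heights} $t_0<\dots<t_N$ are real numbers. The vertical edge from $(i,t_{p-1})$ to $(i,t_p)$ has length $t_p-t_{p-1}$. The horizontal edges, called {\em rungs}, have arbitrary non-negative lengths.

A space $(U,d)$ is {\em $\Gamma$-close to a strip} if there is a metric $\delta$ on $U$, isometric to a subset of a strip, with $d\le\delta\le\Gamma d$.
\end{definition}

\begin{lemma}\label{lem:recognize}
Let $R$ be a connected graph with positive lengths, let $h:V(R)\to\R$ be $1$-Lipschitz, and let $\Lambda\ge1$. Suppose that $P_1,\dots,P_m$ are directed paths such that
\begin{enumerate}
\item[(i)] $h$ increases by at least $\len(e)/\Lambda$ along each edge $e$ of each $P_i$;
\item[(ii)] for $i<j<k$, every path in $R$ from $P_i$ to $P_k$ has a vertex on $P_j$.
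\end{enumerate}
Then $U=\bigcup_iV(P_i)$, with the metric $d_R$, is $3\Lambda$-close to a strip.
\end{lemma}

\begin{proof}
Regard edges as intervals and extend $h$ linearly. Let $p_i(t)$ be the point of $P_i$ at which $h$ is closest to $t$. By (i), the map $p_i$ is $\Lambda$-Lipschitz. Form a strip with $m$ columns and a row at height $\Lambda t$ for each $t\in h(U)$. In that row, give the rung between columns $i$ and $i+1$ length $d_R(p_i(t),p_{i+1}(t))$. Send $x\in U$ to $(i,\Lambda h(x))$ for some $i$ with $x\in P_i$, and let $\delta$ be the resulting metric on $U$. The map $(i,\Lambda t)\mapsto p_i(t)$ is $1$-Lipschitz, so $\delta\ge d_R$.

Suppose $x$ and $y$ are sent to columns $i\le k$. If $i=k$ then $\delta(x,y)\le\Lambda d_R(x,y)$. Otherwise, repeated use of (ii) gives vertices $x=z_i,z_{i+1},\dots,z_k=y$, in this order on a shortest path, with $z_j\in P_j$. We can travel from $(j,\Lambda h(z_j))$ to $(j+1,\Lambda h(z_{j+1}))$ by a rung and then a vertical segment, at a cost of at most
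\[
d_R(z_j,z_{j+1})+2\Lambda|h(z_j)-h(z_{j+1})|\le3\Lambda\, d_R(z_j,z_{j+1}).
\]
Now sum over $j$.
\end{proof}

A {\em $1$-sum} is built from metric spaces called {\em blocks}. One starts with a single block and repeatedly attaches a new block $P$ by identifying a point $z_P\in P$ with an existing point. Distances between blocks are measured through the identified points. The next lemma synchronizes the cuts of different blocks by their distance from a root. A related device for trees appears in \cite{LMM15}.

\begin{lemma}\label{lem:sum}
If every block of a $1$-sum $(T,\delta)$ has $\kappa(P)\le\kappa$, then $\kappa(T)\le224\kappa$.
\end{lemma}

\begin{proof}
Choose a point $o$ in the first block, use it as that block's $z_P$, and put $u(x)=\delta(o,x)$.

We first work in one block $P$, with a measure $\mu_P$ satisfying \eqref{eq:kappa}. Call $\delta(z_P,x)$ the depth of $x\in P$. For $s>0$, define a random partition $\Pi_{P,s}$ as follows. The points of depth at most $s$ form one part, the points of depth greater than $2s$ form another, and the rest are partitioned by $\Pi(\mu_P,s)$. For $s\le0$ the partition is trivial.

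Let $A\subseteq P$ have diameter $r$ and least depth $a$. Outside a set of $s$ of measure $3r/2$, neither $s$ nor $2s$ lies in $[a,a+r]$. For such $s$, the set $A$ can be split only if $a/2\le s<a$, and then with probability at most $\kappa r/s$. Hence
\begin{equation}\label{eq:blockup}
\int\Pr[\Pi_{P,s}\text{ splits }A]\,ds\le3\kappa r.
\end{equation}
Next let $x,y\in P$ have depths $a\ge b$ and distance $r>0$, so $r\le2a$. If $a-b\ge r/8$, they are split for all $s\in(b,a)$. Otherwise $b>3a/4$, and for $s\in[a/2,3a/4]$ they are split with probability at least $1-e^{-r/a}\ge r/(3a)$. In both cases
\begin{equation}\label{eq:blocklow}
\int\Pr[\Pi_{P,s}\text{ splits }\{x,y\}]\,ds\ge r/12.
\end{equation}

For $x\in T$, let $x_P$ be the point at which a route from $x$ enters $P$, so that $\delta(x,y)=\sum_P\delta(x_P,y_P)$. For $t\in[0,\max u]$, let $\Pi_t$ be the common refinement of the pullbacks of the partitions $\Pi_{P,\,t-u(z_P)}$ under the maps $x\mapsto x_P$. Let $\pi$ be the integral over $t$ of the law of $\Pi_t$.

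Let $A\subseteq T$ have diameter $r$. Call $P$ {\em active} if $A_P=\{x_P:x\in A\}$ has at least two points. At most one active block has $z_P\notin A_P$. Indeed, two such blocks would both be traversed by every route from $o$ to $A$, and then the earlier one would not be active. By \eqref{eq:blockup}, this exceptional block contributes at most $3\kappa r$ to $\pi[A]$. Every other active block has $\delta(z_P,A)\le r$, and it splits $A$ only if $0<t-u(z_P)<r$. All these values of $t$ lie in one interval of length $5r$. Thus $\pi[A]\le8\kappa r$.

Finally, take $A=\{x,y\}$. A block with $y_P=z_P\neq x_P$ splits the pair whenever $u(z_P)<t<u(x_P)$. These blocks lie along the route from $o$ to $x$, so the intervals are disjoint. Hence they contribute at most $\pi[x,y]$ to $\delta(x,y)$. The same holds with $x$ and $y$ exchanged. By \eqref{eq:blocklow}, the exceptional block contributes at most $12\pi[x,y]$. So $\pi[x,y]\ge\delta(x,y)/14$, and Observation~\ref{obs:basic}(a) completes the proof.
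\end{proof}

\subsection{Peeling}

A metric space is {\em $\beta$-decomposable} if, for every $\Delta>0$, it has a random partition into sets of diameter at most $\Delta$ that splits each set $A$ with probability at most $\beta\diam(A)/\Delta$. Subsets inherit this property. By the padded decomposition theorem of Klein, Plotkin, and Rao \cite{KPR93} (see also \cite{AGGNT14}), shortest-path metrics of graphs excluding a fixed minor are $\beta$-decomposable, with $\beta$ depending only on the minor.

Let $(X,d)$ be $\beta$-decomposable with positive distances, and let $\emptyset\ne B\subseteq X$. A nonempty $Q\subseteq X\setminus B$ is a {\em Whitney set} for $(X,B)$ if $\diam(Q)<d(Q,B)$. Suppose that every Whitney set carries a metric $\delta_Q$ with $d\le\delta_Q\le\Gamma d$, where $\Gamma\geq1$.

A partition of $X\setminus B$ into Whitney sets extends any metric $\delta$ on $B$ to a $1$-sum $(X,\delta)$. For each part $Q$, choose a $d$-closest pair $q\in Q$, $b\in B$, and attach $(Q,\delta_Q)$ by an edge $qb$ of length $d(q,b)$. Define $\rho:X\to B$ to be the identity on $B$ and to send $Q$ to $b$. For every $x\in X$,
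\begin{equation}\label{eq:move}
d(x,\rho x)\le2d(x,B),\qquad d(x,\rho x)\le\delta(x,\rho x)\le2\Gamma d(x,B).
\end{equation}

The following is a version for sets of the peeling lemma of \cite{LS09}, which builds on \cite{LN05}. Padding is used in a similar way in \cite{LMM15}. Put $C_\beta=13+32\beta$.

\begin{lemma}\label{lem:peel}
The partition can be chosen at random so that the following holds. For every $A\subseteq X$ there is a random variable $Y_A$, depending only on the partition, with $\E Y_A\le C_\beta\diam_d(A)$ and
\[
\diam_d(\rho A)\le Y_A,\qquad\diam_\delta(A)\le\diam_\delta(\rho A)+\Gamma Y_A.
\]
\end{lemma}

\begin{proof}
Choose $\theta\in[0,1)$ uniformly. For each integer $k$, partition the layer
\[
\{x:2^{k+\theta}\le d(x,B)<2^{k+1+\theta}\}
\]
using decomposability with $\Delta=2^{k-1}$. Every part is a Whitney set.

Let $r=\diam_d(A)$ and $a=\max_{x\in A}d(x,B)$. Let $\mathcal E$ be the event that $A$ is not contained in a single part, and put $Y_A=r+4a\mathbf 1_{\mathcal E}$. The two diameter bounds follow from \eqref{eq:move}. It remains to show that $a\Pr[\mathcal E]\le(3+8\beta)r$, which is clear if $a\le2r$. Otherwise, $A$ meets two layers with probability at most $\log_2\frac a{a-r}\le3r/a$. If $A$ lies in one layer, then $\Delta>a/8$ there, so $A$ is split with probability at most $8\beta r/a$.
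\end{proof}

\section{Embeddings of strips}\label{sec:strips}

\begin{theorem}\label{thm:strip}
Every strip $X$ has $\kappa(X)\le10^6\alpha$.
\end{theorem}

A small change in the heights changes distances by a factor close to $1$. After such a change and a rescaling, we may assume that the heights are integers and that all nonzero distances are at least $52$. We may also assume $\diam(X)>0$. Choose $n$ with $2^n\ge\diam(X)$. Add a row at every missing integer height, continuing for $2^{n+2}$ rows above and below $X$. Make the new rungs so long that distances in $X$ do not change. Call this grid $G$, its length function $\ell_0$, and its metric $d$. Its vertical edges have length $1$.

\subsection{Shortening random rows}

Choose $\xi$ uniformly modulo $2^{n+1}$. The row at height $t$ is {\em $k$-marked} if $t\equiv\xi\pmod{2^k}$. For $k=1,\dots,n$, consider the length functions $\ell$ with $0\le\ell\le\ell_{k-1}$ that agree with $\ell_{k-1}$ except on rungs of $k$-marked rows, and that satisfy
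\begin{equation}\label{eq:constraint}
d(p,q)\le200\,\ell(P)+13\cdot2^k\qquad\text{for every simple path $P$ in $G$, with ends $p,q$.}
\end{equation}
These form a compact set containing $\ell_{k-1}$. Let $\ell_k$ be a member of least total length. From now on $\ell=\ell_n$.

\begin{lemma}\label{lem:survive}
For $x,y\in X$ we have $\E\,d_\ell(x,y)\ge d(x,y)/800$.
\end{lemma}

\begin{proof}
Assume $d(x,y)>0$, and choose $k$ with $26\cdot2^k\le d(x,y)<52\cdot2^k$. Then $1\le k\le n$, and \eqref{eq:constraint} gives $d_{\ell_k}(x,y)\ge d(x,y)/400$. The functions $\ell$ and $\ell_k$ differ only in $(k+1)$-marked rows. With probability at least $\frac12$, the height of $x$ differs by at least $2^{k-1}$ from all such rows. In that event, a path from $x$ that visits one of them has $\ell$-length at least $2^{k-1}>d(x,y)/104$. So $d_\ell(x,y)\geq d(x,y)/400$.
\end{proof}

\begin{lemma}\label{lem:enclose}
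Let $x\in X$ and $r=2^k$, with $1\le k\le n$. There is a connected subgraph $Z$ of $G$, of total length $\ell(Z)\le17r$, such that every connected vertex set that meets $B(x,r)$ and avoids $Z$ has diameter at most $12r$. The ball and the diameter are taken in the metric $d$.
\end{lemma}

\begin{proof}
Let $\tau$ be the height of $x$. The columns that meet $B(x,r)$ form an interval $[i,j]$. Let $W$ be the subgrid $[i,j]\times[\tau-4r,\tau+4r]$. Each vertex of $W$ is within $5r$ of a point of the ball in its own column, so $\diam_d(W)\le12r$.

Let $t$ be a $k$-marked height with $2r\le|t-\tau|\le3r$. We claim that $W$ contains a path from $(i,t)$ to $(j,t)$ of $\ell_k$-length at most $r/2$.

Consider a rung $e$ of $W$ at height $t$ with $\ell_k(e)>0$. By minimality, $e$ lies on a path $P$, with ends $p$ and $q$, for which $\ell_k$ gives equality in \eqref{eq:constraint}. Then $d(p,q)\ge13r$, so $P$ is not contained in $W$. Let $P'$ be the maximal subpath of $P$ in $W$ that contains $e$, and let $p',q'$ be its ends. Applying \eqref{eq:constraint} to the two remaining portions of $P$ gives
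\[
200\,\ell_k(P)+13r=d(p,q)\le200\big(\ell_k(P)-\ell_k(P')\big)+26r+d(p',q').
\]
Since $d(p',q')\le12r$, we get $\ell_k(P')\le r/8$. In particular, $P'$ stays within $r/8$ of height $t$ and does not reach the top or bottom row of $W$. One of its ends has a neighbor outside $W$, so that end lies in column $i$ or $j$. Measuring $\ell_k$-distances inside $W$, we conclude that both ends of $e$ are within $r/4$ of $(i,t)$, or both are within $r/4$ of $(j,t)$.

Now take the rightmost vertex $(c,t)$ of $W$ that is within $r/4$ of $(i,t)$. If $c<j$, the rung to its right has positive length, so $(c,t)$ is within $r/4$ of $(j,t)$. This is also true if $c=j$, and the claim follows.

Apply the claim to one height above $\tau$ and one below. Let $Z$ consist of the two paths and the two side columns of $W$. It is connected, and $\ell(Z)\le\ell_k(Z)\le17r$. One of the paths lies above height $\tau+r$ and the other lies below height $\tau-r$. By planarity, a path from $B(x,r)$ cannot leave $W$ without meeting $Z$.
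\end{proof}

\subsection{Merging the small cuts}

\begin{proof}[Proof of Theorem~\ref{thm:strip}]
Fix $\xi$. Finite $L_1$ metrics are non-negative combinations of cut metrics. So Theorem~\ref{thm:edge} gives a measure $\nu$ on cuts of $G$ with
\[
\nu[x,y]\ge d_\ell(x,y)\quad\text{for all }x,y,\qquad\nu[e]\le\alpha\,\ell(e)\quad\text{for every edge }e.
\]
We may assume that $\nu$ is supported on {\em bonds}, that is, cuts with both sides connected. Indeed, the edge set of any cut is a disjoint union of edge sets of bonds, and by parity a pair split by the cut is split by one of these bonds. Note that $\nu[Z]\le\alpha\,\ell(Z)$ for every connected subgraph $Z$.

The {\em order} of a bond is the least integer $m\ge0$ such that one of its sides has $d$-diameter at most $2^m$. Let $\nu_m$ be the restriction of $\nu$ to bonds of order $m$, and put $s_m=4\alpha2^m$. We claim that
\begin{equation}\label{eq:small}
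\nu_m[x,y]\le s_m\qquad\text{for all }x,y\in X.
\end{equation}
For $m\ge n$ this follows from $\nu[x,y]\le\alpha\diam(X)$. For $m<n$, a bond of order $m$ that splits the pair has $x$ or $y$ on its small side. It therefore splits the vertical segment of length $2^{m+1}$ above that point, and this gives \eqref{eq:small}.

Let $\pi$ be the sum, over the orders $m$ that occur, of $s_m$ times the law of $\Pi(\nu_m,s_m)$. By Observation~\ref{obs:basic}(b) and \eqref{eq:small},
\[
\pi[x,y]\ge\tfrac12\nu[x,y]\ge\tfrac12d_\ell(x,y),\qquad\pi[A]\le\sum_m\min\{s_m,\nu_m[A]\}
\]
for $x,y\in X$ and $A\subseteq X$. If $\diam(A)=0$ then $\pi[A]=0$. Otherwise, let $r$ be the least power of two with $r\ge\diam(A)$, and apply Lemma~\ref{lem:enclose} at a point of $A$. If a bond of order $m$ splits $A$ and $2^m>16r$, then both of its sides meet $Z$. Hence
\[
\pi[A]\le\sum_{2^m\le16r}s_m+\nu[Z]\le128\alpha r+17\alpha r\le290\alpha\diam(A).
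\]
Average over $\xi$. Lemma~\ref{lem:survive} and Observation~\ref{obs:basic}(a) give $\kappa(X)\le3200\cdot290\,\alpha<10^6\alpha$.
\end{proof}

\section{From planar graphs to strips}\label{sec:structure}

We now prove Theorem~\ref{thm:structure}. Graphs with at most two vertices are trivial. By contracting edges of length zero, removing loops and redundant parallel edges, and adding very long edges, we may assume that $G$ is a simple $2$-connected plane graph with positive lengths.

A {\em disk} $R$ is the subgraph formed by a cycle $\partial R$ of $G$ and everything drawn inside it. Each bounded face of a $2$-connected subgraph of $G$ determines a disk, and we identify the face with that disk. A disk $R$ is a {\em bigon} if there are points $s,t$ on $\partial R$ such that both $s$-$t$ arcs of $\partial R$, called its {\em sides}, are shortest paths in $R$. The point $t$ may lie in the interior of an edge.

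\subsection{Fans and bigons}

Given a disk $R$, fix a vertex $a\in\partial R$ and a shortest-path tree of $R$ rooted at $a$. The {\em fan} of $R$ is the union of $\partial R$ with the tree paths from $a$ to all vertices of $\partial R$. It is $2$-connected, because adding a path between two distinct vertices of a $2$-connected graph preserves $2$-connectivity.

\begin{lemma}\label{lem:fan}
The vertex set of the fan, with the metric $d_R$, is $3$-close to a strip. Every bounded face of the fan is a bigon.
\end{lemma}

\begin{proof}
List the boundary vertices in cyclic order as $a=b_1,\dots,b_m$, and let $P_i$ be the tree path to $b_i$. We apply Lemma~\ref{lem:recognize} with $h=d_R(a,\cdot)$ and $\Lambda=1$. To check (ii), suppose that $i<j<k$ and that some path from $P_i$ to $P_k$ avoids $P_j$. A tree path from $a$ that has left $P_j$ never returns to it, so we obtain a path from $b_i$ to $b_k$ that avoids $P_j$. This is impossible in a disk, since the ends of these two paths alternate on the boundary.

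The paths $P_i$ form a spanning tree of the fan, and all other edges of the fan lie on $\partial R$. By Euler's formula, there are as many of these other edges as there are bounded faces. Each lies on exactly one bounded face, and each bounded face has at least one of them. So the boundary of a bounded face consists of one edge $xy$ and the tree paths to $x$ and $y$ from their last common ancestor $s$. Since $|h(x)-h(y)|\le\len(xy)$, there is a point $t$ of $xy$ with $h(x)+\len(xt)=h(y)+\len(yt)$. Both boundary arcs from $s$ to $t$ are shortest paths in $R$, and hence in the face.
\end{proof}

\subsection{Expanding the boundary of a bigon}

The next lemma supplies the gain that offsets the losses from peeling. Its proof uses the lexicographically minimal, or discrete infinity-harmonic, Lipschitz extension; see \cite{PSSW09,KRSS15}.

\begin{lemma}\label{lem:expand}
Let $R$ be a bigon and $K\ge3$. There are subgraphs $F_1,F_2$ of $R$, each obtained from $\partial R$ by adding paths between distinct boundary vertices, with the following properties.
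\begin{enumerate}
\item[(a)] Each $V(F_i)$, with the metric $d_R$, is $3K$-close to a strip.
\item[(b)] Multiply the length of every edge of $F_1\cup F_2$ by $K$, and let $d'_R$ be the new metric on $R$. Then $d'_R(x,y)\ge\frac K{11}d_R(x,y)$ for all $x,y\in V(\partial R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For this proof, subdivide an edge if necessary so that $t$ is a vertex. Call the two sides left and right, and let $v(x)$ be the distance from $x$ to the left side. On $V(\partial R)$ define
\[
g_1(x)=d_R(s,x),\qquad g_2(x)=\tfrac13\big(2g_1(x)+v(x)\big).
\]
Both functions are $1$-Lipschitz for $d_R$, and both increase at rate at least $\frac13$ along each side from $s$ to $t$. For boundary vertices $x,y$, we claim that
\begin{equation}\label{eq:coords}
d_R(x,y)\le11M,\qquad\text{where }M=\max_{i=1,2}|g_i(x)-g_i(y)|.
\end{equation}
If $x$ and $y$ lie on the same side, their distance is $|g_1(x)-g_1(y)|$. Suppose $x$ is on the left and $y$ is on the right. Then $v(y)=v(y)-v(x)\le5M$. Passing through the vertex of the left side nearest to $y$ gives $d_R(x,y)\le2v(y)+|g_1(x)-g_1(y)|\le11M$.

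The {\em slope} of a function $g$ on an edge $xy$ is $|g(x)-g(y)|/\len(xy)$. The $1$-Lipschitz extensions of $g_i$ to $V(R)$ form a nonempty compact set. Choose one whose list of slopes, sorted in decreasing order, is lexicographically least, and call it $g_i$ again. Let $F_i$ consist of the edges of slope at least $1/K$, directed so that $g_i$ increases. It contains $\partial R$.

Consider a vertex $w$ of $F_i$ that is not on $\partial R$. Among the edges of largest slope at $w$, one enters $w$ and one leaves it. Otherwise, a small change in $g_i(w)$ would bring all slopes at $w$ below their previous maximum, contrary to our choice. Thus $F_i$ is an acyclic plane digraph whose only source is $s$ and whose only sink is $t$, both on the outer face.

The dual of such a digraph, with the outer face divided into a left and a right face, is acyclic \cite[Section 4.2]{DETT99}. Sweeping across the faces in a topological order of the dual gives directed $s$-$t$ paths $P_1,\dots,P_m$ that cover $F_i$, each lying weakly to the right of its predecessor. In particular, $F_i$ has the stated form. Each $P_j$ divides the disk into a closed left part containing the earlier paths and a closed right part containing the later ones. Therefore Lemma~\ref{lem:recognize} applies with $h=g_i$ and $\Lambda=K$, which proves (a).

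After the edges are lengthened, each $g_i$ has slope at most $1/K$ on every edge of $R$. Hence $d'_R(x,y)\ge KM$, and (b) follows from \eqref{eq:coords}.
\end{proof}

\subsection{The recursive construction}

Let $\beta$ be the decomposability constant of planar metrics, and fix
\[
K=22\,C_\beta^3,\qquad\Gamma=3K^2.
\]
We construct $2$-connected subgraphs $H_0\subseteq H_1\subseteq\cdots$ of $G$ and length functions $\len_0\le\len_1\le\cdots$ on $G$, such that every bounded face of $H_j$ is a bigon for $\len_j$. Write $V_j=V(H_j)$, and write $d_j$ and $\diam_j$ for distance and diameter in $(G,\len_j)$.

Let $\len_0$ be the given length function, so that $d_0=d$, and let $H_0$ be the fan of the disk $G$. Round $j\ge1$ has three steps.
\begin{enumerate}
\item Apply Lemma~\ref{lem:expand} in every bounded face of $H_{j-1}$, with lengths $\len_{j-1}$. Add all the subgraphs $F_1$ to $H_{j-1}$ to obtain $H_j'$. Then add all the subgraphs $F_2$ to obtain $H_j''$.
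\item Put $\len_j=K\len_{j-1}$ on the edges of $H_j''$, and $\len_j=\len_{j-1}$ elsewhere.
\item Add the fan of every bounded face of $H_j''$, computed with $\len_j$, to obtain $H_j$.
\end{enumerate}

\begin{lemma}\label{lem:rounds}
There is an $n$ with $H_n=G$. For every $j\ge1$:
\begin{enumerate}
\item[(a)] $\len_j(e)\le K\len_0(e)$ for each edge $e$ outside $H_{j-1}$.
\item[(b)] $d_j(x,y)\ge\frac K{11}d_{j-1}(x,y)$ for all $x,y\in V_{j-1}$.
\item[(c)] In the metric $d_j$, every Whitney set for any of the three pairs
\begin{equation}\label{eq:pairs}
\big(V(H_j'),V_{j-1}\big),\qquad\big(V(H_j''),V(H_j')\big),\qquad\big(V_j,V(H_j'')\big)
\end{equation}
is $\Gamma$-close to a strip.
\end{enumerate}
\end{lemma}

\begin{proof}
An edge outside $H_{j-1}$ is not lengthened before round $j$, which gives (a). For (b), break a $d_j$-shortest path at its vertices in $V_{j-1}$. Each portion joins two boundary vertices within a single bounded face of $H_{j-1}$, so Lemma~\ref{lem:expand}(b) applies to it.

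For (c), note that a shortest path between two points of a Whitney set for $(X,B)$ avoids $B$. For the first two pairs, the Whitney set $Q$ therefore lies in one face $R$ of $H_{j-1}$, and $d_j=d'_R$ on $Q$. Moreover, $Q$ is contained in $V(F_1)$ for the first pair and in $V(F_2)$ for the second. Since $d_R\le d'_R\le Kd_R$, Lemma~\ref{lem:expand}(a) shows that $Q$ is $3K^2$-close to a strip. For the third pair, use Lemma~\ref{lem:fan} in the same way in a face of $H''_j$.

Finally, suppose that the subgraphs $H_j$ stabilize at some $H\ne G$. As $G$ is $2$-connected, some path joins two distinct vertices of $H$ and uses no edge of $H$. Its length never changes. This contradicts (b), because $K>11$.
\end{proof}

We can now define the random metric $\delta$. The first block is $V_0$, with the metric given by Lemma~\ref{lem:fan}. For $j=1,\dots,n$, extend $\delta$ from $V_{j-1}$ to $V_j$ by applying Lemma~\ref{lem:peel} to the three pairs in \eqref{eq:pairs}. All three applications use the metric $d_j$ and the metrics $\delta_Q$ from Lemma~\ref{lem:rounds}(c). The random partitions are all independent. An edge is a strip, so $(V(G),\delta)$ is a $1$-sum of subsets of strips. The metric of each block dominates some $d_j$, so $\delta\ge d$.

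Let $\rho_j:V_j\to V_{j-1}$ be the composition of the three retractions of round $j$. Take $x\in V_j$ and $z\in V_{j-1}$. By \eqref{eq:move}, each retraction at most triples the $d_j$-distance to $z$. Together with Lemma~\ref{lem:rounds}(b), this gives
\begin{equation}\label{eq:point}
d_j(x,\rho_jx)\le\delta(x,\rho_jx)\le26\Gamma\,d_j(x,z),
\qquad
d_{j-1}(\rho_jx,z)\le\tfrac{11\cdot27}{K}\,d_j(x,z)\le\tfrac12d_j(x,z).
\end{equation}
Similarly, for every fixed $A\subseteq V_j$, three uses of Lemma~\ref{lem:peel} and one of Lemma~\ref{lem:rounds}(b) give
\begin{align}
\E\diam_{j-1}(\rho_jA)&\le\tfrac{11}{K}C_\beta^3\diam_j(A)=\tfrac12\diam_j(A),\label{eq:contract}\\
\E\big[\diam_\delta(A)-\diam_\delta(\rho_jA)\big]&\le3\Gamma C_\beta^3\diam_j(A).\label{eq:cost}
\end{align}

For $x\in V(G)$, put $x_n=x$ and $x_{j-1}=\rho_j(x_j)$. We first bound the total displacement of a point, for every outcome of the random choices.

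\begin{lemma}\label{lem:drift}
For all $x$ and $j$, both $\delta(x,x_j)$ and $d_j(x,x_j)$ are at most $52\Gamma K\,d(x,V_j)$.
\end{lemma}

\begin{proof}
Take a $d$-shortest path from $x$ to $V_j$. For $j\le i\le n$, let $z_i$ be its first vertex in $V_i$, so that $z_n=x$. For $i>j$, let $a_i$ be the $\len_0$-length of the portion from $z_i$ to $z_{i-1}$. This portion has no edge in $H_{i-1}$, so $d_i(z_i,z_{i-1})\le Ka_i$ by Lemma~\ref{lem:rounds}(a).

Put $b_i=d_i(x_i,z_{i-1})$ for $j<i\le n$, and $b_{n+1}=0$. The second part of \eqref{eq:point} gives
\[
b_i\le d_i(x_i,z_i)+Ka_i\le\tfrac12b_{i+1}+Ka_i.
\]
Hence $\sum_{i>j}b_i\le2K\,d(x,V_j)$. By the first part of \eqref{eq:point}, we have $d_j(x_i,x_{i-1})\le\delta(x_i,x_{i-1})\le26\Gamma b_i$ for $i>j$. Summing over $i$ proves both bounds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Let $A\subseteq V(G)$ have $d$-diameter $r$, fix $a\in A$, and write $A_j=\{x_j:x\in A\}$. Let $m$ be the least index with $d(a,V_m)\le2r$.

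If $m\ge1$, then every $d$-shortest path between points of $A$ stays within $2r$ of $a$ and so avoids $V_{m-1}$. Lemma~\ref{lem:rounds}(a) gives $\diam_m(A)\le Kr$, and this also holds if $m=0$. Every point of $A$ is within $3r$ of $V_m$. By Lemma~\ref{lem:drift},
\[
\diam_\delta(A)\le\diam_\delta(A_m)+312\,\Gamma Kr,\qquad\diam_m(A_m)\le313\,\Gamma Kr.
\]
The set $A_j$ is independent of the partitions of rounds $1,\dots,j$. Therefore \eqref{eq:contract} gives
\[
\E\diam_j(A_j)\le2^{j-m}\cdot313\,\Gamma Kr\qquad(0\le j\le m).
\]
Finally, by \eqref{eq:cost} and the bound $\delta\le3d_0$ on $V_0$,
\[
\E\diam_\delta(A_m)\le3\,\E\diam_0(A_0)+3\Gamma C_\beta^3\sum_{j=1}^m\E\diam_j(A_j)=O(r).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kappa}]
By Theorem~\ref{thm:strip} and Lemma~\ref{lem:sum}, every $1$-sum of subsets of strips has $\kappa=O(\alpha)$. Now apply Theorem~\ref{thm:structure} and Observation~\ref{obs:basic}(c).
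\end{proof}

\section{The flow/cut gap}

We use the duality theorem of \cite[Section 3]{CKRV12}, which is also stated in \cite{LMM15}. Given functions $\ell_v:E(v)\to\R_+$ for $v\in V$, put
\[
\len(uv)=\ell_u(uv)+\ell_v(uv),\qquad\psi_v(\theta)=\cp_v\big(\{e\in E(v):\ell_v(e)\ge\theta\}\big).
\]
The theorem says that
\begin{equation}\label{eq:dual}
\lambda^*=\min_{\{\ell_v\}}\ \frac{\sum_v\int_0^\infty\psi_v(\theta)\,d\theta}{\sum_iD_i\,d_{\len}(s_i,t_i)}.
\end{equation}
Theorem~\ref{thm:main} follows from Theorem~\ref{thm:kappa} and the next lemma.

\begin{lemma}\label{lem:round}
If every shortest-path metric $X$ on $G$ has $\kappa(X)\le\kappa$, then $\Phi^*\le4\kappa\lambda^*$ for all polymatroid capacities and demands on $G$.
\end{lemma}

\begin{proof}
Take a minimizer in \eqref{eq:dual} and a measure $\mu$ that satisfies \eqref{eq:kappa} for $d_{\len}$. Assign each edge $e$ to an endpoint $v$ with $\ell_v(e)\ge\len(e)/2$. For a cut $S$, let $\theta_v(S)$ be the least value of $\ell_v$ on the edges that leave $S$ and are assigned to $v$. If there are none, put $\theta_v(S)=\infty$. By monotonicity, $\cp(S)\le\sum_v\psi_v(\theta_v(S))$.

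If $\theta_v(S)\le\theta$, then $S$ splits $B(v,2\theta)$. Hence $\mu\{S:\theta_v(S)\le\theta\}\le4\kappa\theta$. The function $\psi_v$ is non-increasing, so each set $\{\theta\geq0:\psi_v(\theta)>z\}$ is empty or is an interval starting at $0$. Writing $|\cdot|$ for its length, we get
\[
\int\psi_v(\theta_v(S))\,d\mu(S)\le\int_0^\infty4\kappa\,\big|\{\theta\geq0:\psi_v(\theta)>z\}\big|\,dz=4\kappa\int_0^\infty\psi_v(\theta)\,d\theta.
\]
Therefore
\[
\Phi^*\sum_iD_i\,d_{\len}(s_i,t_i)\le\Phi^*\sum_iD_i\,\mu[s_i,t_i]\le\int\cp(S)\,d\mu(S)\le4\kappa\sum_v\int_0^\infty\psi_v(\theta)\,d\theta,
\]
and \eqref{eq:dual} completes the proof.
\end{proof}

\subsection{Surfaces and apices}

\begin{corollary}\label{cor:genus}
Suppose that deleting at most $a$ vertices from $G$ leaves a graph of Euler genus at most $g$. Then the polymatroid flow/cut gap of $G$, and the value of $\kappa$ for every shortest-path metric on $G$, are bounded in terms of $a$ and $g$.
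\end{corollary}

\begin{proof}
These graphs form a proper minor-closed family. So we may assume that the lengths are positive, and all metrics below are $\beta$-decomposable with $\beta=\beta(a,g)$.

Let $B$ be the vertex set of a shortest path in $G$, possibly a single vertex. It is isometric to a subset of the line, so $\kappa(B)=1$. Every Whitney set for $(V(G),B)$ is isometric to a subset of a component of $G-B$. Lemma~\ref{lem:peel} with $\Gamma=1$, Lemma~\ref{lem:sum}, and Observation~\ref{obs:basic}(c) give $\kappa(G)\le448\,C_\beta\,\kappa'$, where $\kappa'\geq1$ is an upper bound on $\kappa$ for the components of $G-B$.

Use this first to delete the $a$ vertices, one at a time. In each remaining component, there are at most $2g$ paths from the root of a shortest-path tree whose deletion leaves a planar graph \cite{Epp03,EW05}. Delete these in turn. What is left of each path at its turn is empty or is a shortest path in its component. Theorem~\ref{thm:kappa} now gives $\kappa(G)\le(448\,C_\beta)^{a+2g}\cdot O(\alpha)$, and Lemma~\ref{lem:round} bounds the gap.
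\end{proof}

Our argument does not handle vortices or general clique-sums, so it does not bound the vertex-capacitated gap in every proper minor-closed family.

\end{document}
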